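\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\cS}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Tight communication bounds for\\ finding low-discrepancy colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the communication complexity of Spencer's theorem. Each of $n$ players holds a subset of $n$ elements, and the players write on a common blackboard. For every constant $t$, finding a coloring of discrepancy $t\sqrt n$ takes $\Omega(n^2)$ bits. Thus no interactive randomized protocol saves more than a constant factor over writing down the whole input. For matrices with entries in $\{-1,0,1\}$ we also find the trade-off between Spencer's bound and random coloring. For $6\le t\le\sqrt{(2-\gamma)\ln n}$ and any fixed $\gamma>0$, the complexity is $\tilde\Theta(n+n^2e^{-t^2})$. The lower bounds hold for random inputs and rest on a new dimension-free inequality: a protocol with $B$ bits on $m$ random rows can shift a band-limited statistic of the row sums by only $\tilde O(\sqrt B)$, whereas the mutual information bound allows $\sqrt{mB}$. The same argument gives $\Omega(n^2/\log n)$ query lower bounds for black-box discrepancy minimization and for sampling from well-rounded polytopes.
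\end{abstract}

\section{Introduction}

Discrepancy minimization asks for a coloring $x\in\cube$ that makes every entry of $Ax$ small. It underlies rounding and geometric approximation~\cite{BN}, the design of experiments~\cite{HSSZ}, and fair division among groups~\cite{MS}. For an $n\times n$ matrix with entries in $[-1,1]$, a random coloring gives $\|Ax\|_\infty=O(\sqrt{n\log n})$ without looking at $A$. Spencer~\cite{Spencer} proved that $6\sqrt n$ can always be attained. Colorings of discrepancy $O(\sqrt n)$ can be found in polynomial time~\cite{Bansal,LM}, and even in nearly linear time~\cite{JSS}.

In this work we ask how much information about the rows is needed to beat the random coloring. Each row belongs to a different player, as when the rows are the valuations of different agents. A player may compute anything about its row, and only communication is charged. To our knowledge, nothing was known beyond two elementary bounds: most players have to speak, which takes $\Omega(n)$ bits, and $O(n^2)$ bits describe the input.

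The obstacle to a better lower bound is that a solution reveals little. It has only $n$ bits, so the mutual information between input and output cannot give more than $\Omega(n)$. A random instance also has no hidden vector to recover. It has exponentially many solutions, and the players may choose any of them.

\paragraph{Contribution}
First, we prove a dimension-free bound on how far a protocol can fit its output to random rows (Theorem~\ref{thm:bias}). It implies that, after $o(n^2)$ bits, the numbers $(Ax)_i/\sqrt n$ still have a Gaussian histogram. Second, we deduce that Spencer's bound costs $\Theta(n^2)$ bits. Third, we determine the cost of the discrepancies between Spencer's bound and random coloring, up to logarithmic factors. The matching protocol works for every input (see Table~\ref{tab:one}). Finally, we transfer the lower bound to oracle models (see Table~\ref{tab:two}).

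\begin{table}[h]
\centering
\caption{Bits needed to find $x\in\cube$ with small $\|Ax\|_\infty$, for $A\in\{-1,0,1\}^{n\times n}$ with one row per player. The numbers $t$ and $c$ are fixed.}\label{tab:one}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Discrepancy & Source & Communication\\\hline
$t\sqrt n$, \ $t\ge6$ & elementary, using \cite{Spencer} & $\Omega(n)$ and $O(n^2)$\\\cline{2-3}
 & Proposition~\ref{prop:spencer} & $\Theta(n^2)$\\\hline
$\sqrt{cn\ln n}$, \ $0<c\le1$ & Propositions~\ref{prop:lower}, \ref{prop:upper} & $\tilde\Theta(n^{2-c})$\\\hline
$\sqrt{cn\ln n}$, \ $1\le c<2$ & Propositions~\ref{prop:lower}, \ref{prop:upper} & $\tilde\Theta(n)$\\\hline
$\sqrt{cn\ln n}$, \ $c>2$ & random coloring & $0$\\\hline
\end{tabular}
\end{table}

\paragraph{Related works}
Quadratic communication lower bounds are known for finding an approximate null vector~\cite{DKS} and for solving linear systems~\cite{VWW}. In those problems the input essentially determines the answer. Distributed data processing inequalities~\cite{BGMNW} concern a planted parameter, which our instances lack. Barriers for random discrepancy problems have been proved for restricted classes such as stable algorithms~\cite{GKPX}, while our protocols are arbitrary. Hopkins, Raghavendra and Shetty~\cite{HRS} connect the two subjects in a different way, using communication lower bounds to prove that good colorings exist. Theorem~\ref{thm:bias} can be read as a generalization bound. The standard information bound~\cite{RZ,XR} is weaker by a factor of about $\sqrt m$. Gains that grow with the number of parties were obtained in~\cite{BDP} for algorithms that average local models.

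Our proof uses several known techniques. Bounding a supremum through the variational formula for entropy is the PAC-Bayesian method~\cite{Catoni,Zhiv}. That large sets have nearly Gaussian projections in most directions was proved and applied to communication by Chakrabarti and Regev~\cite{CR}. Lemma~\ref{lem:lift} expresses a related fact through hypercontractivity. Lemma~\ref{lem:coins} uses the binary expansion sampler (see~\cite{KY}), and Lemma~\ref{lem:energy} is a form of the John--Nirenberg inequality for martingales~\cite{Garsia}. Our protocol freezes rows that reach a threshold, as in~\cite{LM}.

\paragraph{Comparison to the recent work \cite{Vempala}}
Vempala proved that uniform sampling from a convex body takes $\Omega(n^2/\log^2n)$ membership queries. His bodies are parallelepipeds with one long hidden direction and radius ratio $O(n)$, and his proof shows that locating this direction is expensive. Our bodies have radius ratio $\sqrt n$, and we show that it is expensive to find \emph{any} of their points at the typical distance from the center. We take from~\cite{RV,Vempala} the observation that reporting the first violated constraint keeps the rows independent. His lower bounds for optimization and volume are not covered by our results.

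\begin{table}[h]
\centering
\caption{Query complexity. The ratio is that of the given outer and inner radii.}\label{tab:two}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Task & Oracle & Source & Queries\\\hline
Discrepancy $O(\sqrt n)$ & one entry of $Ax$ & Proposition~\ref{prop:query} & $\Theta(n^2/\log n)$\\\hline
Discrepancy $O(\sqrt n)$ & $\|Ax\|_\infty$ & Proposition~\ref{prop:query} & $\Omega(n^2/\log n)$\\\hline
Sampling, ratio $O(n)$ & membership & \cite{Vempala} & $\Omega(n^2/\log^2 n)$\\\hline
Sampling, ratio $\sqrt n$ & membership & Proposition~\ref{prop:sampling} & $\Omega(n^2/\log n)$\\\hline
\end{tabular}
\end{table}

\paragraph{Organization}
We fix the model and recall the results we need in \S\ref{sec:background}. The main inequality is in \S\ref{sec:bias}. We apply it to communication in \S\ref{sec:comm} and to queries in \S\ref{sec:query}, and \S\ref{sec:conclude} lists open questions. Complete proofs are in the appendices.

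\section{Background: blackboard protocols and colorings}\label{sec:background}

There are $m$ players, and player $i$ holds row $a_i$ of an $m\times n$ matrix $A$. A deterministic protocol is a binary tree. At each internal node a specified player writes a bit that depends on its row, and each leaf carries an output $x\in\cube$. The output itself is not charged. A randomized protocol is a distribution over deterministic ones, and its cost is the largest depth. We write $\CC(n,t)$ for the least cost of a randomized protocol that, for every $A\in\{-1,0,1\}^{n\times n}$, outputs with probability at least $2/3$ a coloring with $\|Ax\|_\infty\le t\sqrt n$.

For the query bounds we need a finer measure. A \emph{$(B,D)$-protocol} is one whose trees have at most $2^B$ leaves and depth at most $D$. A protocol of cost $B$ is a $(B,B)$-protocol.

Let $\mu$ be the uniform measure on $\cube$. The rows are \emph{random} if they are independent with law $\mu$. The inputs that reach a node form a product set $R_1\times\dots\times R_m$, so random rows remain independent given the node. Throughout, $Z$ is a standard Gaussian variable, $C$ denotes absolute constants, and tildes hide logarithmic factors.

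\subsection{Existing colorings}

\begin{theorem}[Spencer \cite{Spencer}]\label{thm:spencer}
For large $n$ and every $A\in[-1,1]^{n\times n}$, there is $x\in\cube$ with $\|Ax\|_\infty\le6\sqrt n$.
\end{theorem}

The next result is the sharp subgaussian bound for the Gram--Schmidt walk of~\cite{BDGL}.

\begin{theorem}[Harshaw, S\"avje, Spielman and Zhang \cite{HSSZ}]\label{thm:gsw}
Let $X$ be a matrix with $K$ columns, the largest of which has Euclidean norm $\xi$, and let $0<\eta<1$. There is a random $z\in\{\pm1\}^K$ such that, for all vectors $u,v$,
\[
\E\exp\big(\ip uz+\ip v{Xz}\big)\le\exp\Big(\frac{\|u\|_2^2}{2(1-\eta)}+\frac{\xi^2\|v\|_2^2}{2\eta}\Big).
\]
\end{theorem}

\subsection{Two standard inequalities}

For $g:\cube\to\mathbb C$ with Fourier coefficients $\hat g(S)$, hypercontractivity~\cite[Chapters 9, 10]{OD} states that, for $q\ge2$ and $0\le\lambda\le1$,
\begin{equation}\label{eq:hyper}
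\|g\|_q^2\le\sum_S(q-1)^{|S|}|\hat g(S)|^2,\qquad \sum_S\lambda^{|S|}|\hat g(S)|^2\le\|g\|_{1+\lambda}^2 .
\end{equation}
The complex case follows from the real one because the noise operator is positive. For probability measures $P,Q$ and a real function $g$ on a finite set, the variational formula gives
\begin{equation}\label{eq:dv}
\E_Q\,g\le\KL(Q\|P)+\ln\E_P\,e^g .
\end{equation}

\section{Dimension-free bound on the bias of a protocol}\label{sec:bias}

For $W\ge1$, a \emph{$W$-test} is a real-valued finite sum $h(s)=\sum_kc_ke^{\ii\omega_ks}$ with $\sum_k|c_k|\le1$ and real frequencies $|\omega_k|\le W$. In particular $|h|\le1$. For $x\in\cube$ put
\[
h_x(a)=h\big(\ip ax/\sqrt n\big),\qquad \bar h=\E_\mu h_x,\qquad \bias_h(A,x)=\sum_{i=1}^m\big(h_x(a_i)-\bar h\big).
\]
The mean $\bar h$ does not depend on $x$. We want to bound the bias when $x$ is the output of a protocol. We begin by generating the transcript from fair coins. Densities are taken with respect to $\mu$.

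\begin{lemma}\label{lem:coins}
Fix a deterministic $(B,D)$-protocol on random rows and an integer $\ell\ge1$, and put $T=D\ell$. There is a process of probability densities $f_{i,s}$, with $f_{i,0}=1$, driven by independent uniform signs $\varepsilon_1,\varepsilon_2,\dots$, with the following properties.

1) At step $s$ only the density of one player $i_s$ changes, by $f_{i_s,s}=f_{i_s,s-1}+\varepsilon_sd_s$. The index $i_s$ and the function $d_s$ are determined by $\varepsilon_1,\dots,\varepsilon_{s-1}$, and $|d_s|\le f_{i_s,s-1}$.

2) The process almost surely stops at a leaf. If the rows are then drawn independently from the final densities, the leaf and the rows have the same joint law as in the protocol.

3) Let $I_{i,s}=\max_{s'\le s}\log_2\|f_{i,s'}\|_\infty$. Outside an event of probability $2^{-B}+D2^{-\ell}$, the process stops by time $T$ and, for every $b\ge2\ell$, at most $4B/b$ players have $I_{i,T}\ge b$.
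\end{lemma}

For each fixed $x$, the conditional mean of the bias is now a martingale. A union bound over $x$ costs $n$ nats, which is too much. The next lemma lowers this cost to order $bW^2$ for players that have revealed at most $b$ bits.

\begin{lemma}\label{lem:lift}
Let $h$ be a $W$-test, $b\ge W^2$, $q\ge2$ and $\kappa=32qbW^2$. There are a finite set $\Theta$, probability measures $P$ and $(Q_x)_{x\in\cube}$ on $\Theta$, and a function $H:\cube\times\Theta\to\R$ such that, for every $x$:

1) $\KL(Q_x\|P)\le\kappa$;

2) $\E_{\theta\sim Q_x}H(a,\theta)=h_x(a)$ for every $a$;

3) $\big\|\E_{a\sim\mu}[f(a)H(a,\cdot)]\big\|_{L^q(Q_x)}\le2$ for every probability density $f\le4^b$.
\end{lemma}

The function $H$ is the multilinear extension of $x\mapsto h_x(a)$, evaluated far outside the cube. It can be exponentially large. Part 3) says that the large values cancel when $a$ is averaged over any set that is not too small.

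\begin{theorem}[Bias of a protocol]\label{thm:bias}
Let the rows be random, let $h$ be a $W$-test, and let $x$ be the output of a randomized protocol.

1) Fix $0<\delta<1$, and let $n$ be large in terms of $\delta$ and $W$. For $m\le n$ and every $(\delta^3n^2,n^4)$-protocol,
\[
\Pr\big(|\bias_h(A,x)|>65\,W\delta n\big)\le e^{-\delta^2n/4}.
\]

2) For all $m,n$ and every protocol of cost at most $B$, where $B\ge\max\{2,mW^2\}$ is an integer,
\[
\E\,|\bias_h(A,x)|\le CW^2\sqrt B\,\ln^3B .
\]
\end{theorem}

\noindent\textbf{Sketch of proof for Theorem~\ref{thm:bias}}: We group the steps by how much their speaker has already revealed. At most $O(B/b)$ players reach $b$ bits. For the steps at this level, we replace $h_x$ by $H(\cdot,\theta)$, average an exponential martingale over $\theta\sim P$, and pass to $Q_x$ by~\eqref{eq:dv}. This holds for all $x$ at once and costs $\tilde O(b)$. Since only one density changes at a time, the quadratic variation is governed by the number of players involved. Each level therefore contributes about $\sqrt{(B/b)\cdot b}=\sqrt B$. Appendix~\ref{app:bias} has the details.

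\begin{remark}
The order $\sqrt B$ is attained. Let $n=mb$ with $b\le m$, let each player write its entries on its own block of $b$ columns, and let $x$ copy them. Then $B=mb$, and the expected bias for $h=\sin$ is $m\sin(b/\sqrt n)\cos^{n-b}(1/\sqrt n)=\Theta(\sqrt B)$. The separation of the rows is also essential: a party who sees all of $A$ can write a Spencer coloring in $n$ bits.
\end{remark}

\begin{corollary}[Gaussian histogram]\label{cor:gauss}
For all $\alpha,\zeta\in(0,1]$ there is $c>0$ such that the following holds for large $n$. Let there be $m$ random rows, where $\alpha n\le m\le n$. With probability at least $1-e^{-cn}$, the output of any $(cn^2,n^4)$-protocol satisfies
\[
\sup_{s\in\R}\Big|\frac1m\#\{i:\ip{a_i}x\le s\sqrt n\}-\Pr(Z\le s)\Big|\le\zeta .
\]
\end{corollary}

\section{Tight communication bounds for discrepancy minimization}\label{sec:comm}

\subsection{Spencer's regime}

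\begin{proposition}\label{prop:spencer}
For all $t>0$ and $\alpha\in(0,1]$ there is $c>0$ such that the following holds for large $n$. On $m$ random rows, where $\alpha n\le m\le n$, a $(cn^2,n^4)$-protocol achieves $\|Ax\|_\infty\le t\sqrt n$ with probability at most $e^{-cn}$. Consequently, $\CC(n,t)=\Theta(n^2)$ for every fixed $t\ge6$. The same bound $\Theta(n^2)$ holds for set systems, that is, for $A\in\{0,1\}^{n\times n}$.
\end{proposition}

The proposition covers the symmetric binary perceptron at every constant density $\alpha\le 1$ and every threshold. Corollary~\ref{cor:gauss} gives the same conclusion for the one-sided constraints $\ip{a_i}x\ge-t\sqrt n$. If every player broadcasts $O(\log n)$ bits per round, then $\Omega(n/\log n)$ rounds are needed.

\subsection{Between Spencer's bound and random coloring}

A random coloring violates the bound $t\sqrt n$ on roughly $k=ne^{-t^2/2}$ random rows. We show that repairing them costs about $k^2$ bits.

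\begin{proposition}\label{prop:lower}
Fix $0<\gamma<2$. Let $n$ be large and $1\le t\le\sqrt{(2-\gamma)\ln n}$. A protocol that achieves $\|Ax\|_\infty\le t\sqrt n$ with probability at least $1/2$ on $n$ random rows has cost $\Omega\big((n+n^2e^{-t^2})/\ln^{27}n\big)$.
\end{proposition}

Algorithm~\ref{alg} matches this bound. It merges the columns into $\tilde O(k)$ blocks with random signs and colors the blocks in a few rounds. A player reveals its block sums only when its running sum comes close to the limit. The Gram--Schmidt walk then keeps that sum almost still, while barely increasing the variance of the other rows. The parameters are
\[
\Lambda=\lceil\ln n\rceil,\qquad\eta=1/\Lambda,\qquad k=\lceil410\,ne^{-t^2/2}\rceil,\qquad R=\Lambda^5,\qquad K=k\Lambda^6 .
\]

\begin{algorithm}[h]
\caption{Blackboard protocol for discrepancy $t\sqrt n$}\label{alg}
\begin{enumerate}
\item If $RK>n$, all players write their rows. Output a coloring given by Theorem~\ref{thm:spencer} and stop.
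\item Split $[n]$ into $RK$ nearly equal blocks, and group these into $R$ batches of $K$ blocks. Draw public uniform signs $\tau\in\cube$. Player $i$ computes $M_{iJ}=\sum_{j\in J}A_{ij}\tau_j$ for each block $J$. Set $F=\emptyset$.
\item For each batch in turn:
\begin{enumerate}
\item Draw public signs $(z_J)$ for its blocks by Theorem~\ref{thm:gsw}, applied to the matrix $(M_{iJ})$ with $i\in F$ and $J$ in the batch. Use independent signs if this matrix is empty or zero. Set $x_j=\tau_jz_J$ for $j\in J$.
\item Each player writes whether its sum over the columns colored so far exceeds $(t-2\eta)\sqrt n$ in absolute value. As long as $|F|<k$, the players outside $F$ who say yes join $F$, one at a time, and write all their numbers $M_{iJ}$.
\end{enumerate}
\item Output $x$.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{prop:upper}
Let $n$ be large and $6\le t\le\sqrt{2\ln n}$. Algorithm~\ref{alg} has cost $O\big((n+n^2e^{-t^2})\ln^{22}n\big)$. For every $A\in\{-1,0,1\}^{n\times n}$, it achieves $\|Ax\|_\infty\le t\sqrt n$ with probability at least $2/3$.
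\end{proposition}

Together the two propositions give $\CC(n,t)=\tilde\Theta(n+n^2e^{-t^2})$ for $6\le t\le\sqrt{(2-\gamma)\ln n}$. In particular, random rows are the worst case up to logarithmic factors. For $t^2\ge2\ln(6n)$, a random coloring succeeds with no communication.

\section{Query lower bounds}\label{sec:query}

Proposition~\ref{prop:spencer} and Corollary~\ref{cor:gauss} charge only for the number of leaves, as long as the depth is at most $n^4$. They therefore apply to oracles whose answers depend on all the rows.

\begin{proposition}\label{prop:query}
Fix $t\ge6$ and let $A\in\{\pm1\}^{n\times n}$. An algorithm may query any $y\in\cube$ and receive either $\|Ay\|_\infty$ or one entry of $Ay$ of its choice. The randomized query complexity of finding $x\in\cube$ with $\|Ax\|_\infty\le t\sqrt n$ is $\Theta(n^2/\log n)$. The upper bound uses only entry queries.
\end{proposition}

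Next consider the polytope $K_A=\{y\in[-1,1]^n:\|Ay\|_\infty\le\sqrt n\}$ for $A\in\{\pm1\}^{n\times n}$. It is symmetric, has at most $4n$ facets, and lies between the centered balls of radii $1$ and $\sqrt n$.

\begin{proposition}\label{prop:sampling}
There is $c>0$ such that, for large $n$ and random rows, an algorithm with at most $cn^2/\ln n$ membership queries to $K_A$ finds $y\in K_A$ with $\|y\|_2^2\ge n/20$ with probability at most $2e^{-cn}$. On average over $A$, its output is at total variation distance $1-o(1)$ from the uniform distribution on $K_A$.
\end{proposition}

\section{Concluding remark}\label{sec:conclude}

We have shown that Spencer's bound requires a constant fraction of the input to be communicated, and we have found the cost of weaker bounds up to logarithmic factors. The lower bounds come from one inequality for the bias of a protocol.

Three questions remain. 1) What is the complexity when a few players hold many rows each? Our argument uses that each step changes the law of a single row. 2) Can the logarithmic factors in Theorem~\ref{thm:bias} and in the trade-off be removed? We have not tried to optimize their exponents. 3) Do the lower bounds hold for quantum communication?

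\appendix

\section{Proof of technical lemmas}

\subsection{Proof of Lemma~\ref{lem:coins}}

\begin{proof}
Contract the nodes at which only one child can be reached. At a node with product set $R_1\times\dots\times R_m$, the densities are $f_i=\mathbf 1_{R_i}/\mu(R_i)$. The speaker $i$ splits $R_i$ into two parts, with uniform densities $f^0$ and $f^1$. Thus $f_i=(1-p)f^0+pf^1$, where $p$ is the conditional probability that it writes $1$. Using a fresh sign each time, repeat the step
\[
p\leftarrow p+\varepsilon_s\min\{p,1-p\},\qquad f_i\leftarrow(1-p)f^0+pf^1
\]
until $p\in\{0,1\}$, and then move to child $p$. After a leaf is reached, set $i_s=1$ and $d_s=0$.

Before that time, $d_s=\min\{p,1-p\}(f^1-f^0)$. Since $f^0$ and $f^1$ have disjoint supports, $|d_s|\le f_i$. This proves 1). Each step ends the loop with probability at least $1/2$. Also $p$ is a bounded martingale, so the loop ends at $1$ with the correct probability. Given a leaf, the rows of the protocol are independent and uniform on the sets $R_i$. This proves 2).

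There are at most $D$ loops, and each exceeds $\ell$ steps with probability at most $2^{-\ell}$. The leaves of probability below $2^{-2B}$ have total probability at most $2^{-B}$. Exclude these events, and let $R_1\times\dots\times R_m$ be the final set. Then $\sum_i\log_2(1/\mu(R_i))\le2B$. A density at most doubles in one step, and the sets only shrink, so $I_{i,T}\le\ell+\log_2(1/\mu(R_i))$. Hence at most $2B/(b-\ell)\le4B/b$ players have $I_{i,T}\ge b$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lift}}

\begin{proof}
If $n\le\kappa$, take $\Theta=\cube$, $P=\mu$, $Q_x=\delta_x$ and $H(a,\theta)=h_\theta(a)$. All three claims are immediate.

Otherwise put $r=\sqrt{n/\kappa}>1$. Let $P$ be uniform on $\Theta=\{\pm r\}^n$, and let $Q_x$ be the product measure on $\Theta$ with mean $x$. Each coordinate has chi-squared divergence $1/r^2$ from uniform, so $\KL(Q_x\|P)\le n/r^2=\kappa$.

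For $|\omega|\le W$, put $\varphi=\omega/\sqrt n$ and define
\[
\chi_\omega(a,\theta)=\prod_{j=1}^n(\cos\varphi+\ii a_j\theta_j\sin\varphi),\qquad H=\operatorname{Re}\sum_kc_k\chi_{\omega_k}.
\]
This is multilinear in $\theta$, and $\chi_\omega(a,x)=e^{\ii\varphi\ip ax}$ for $x\in\cube$. This proves 2). By the triangle inequality, it suffices to prove 3) for a single $\chi_\omega$.

Write $\theta=x+\xi$. For each coordinate,
\[
\cos\varphi+\ii a_j\theta_j\sin\varphi=e^{\ii\varphi a_jx_j}\big(1+\xi_j(\ii a_j\sin\varphi\cos\varphi+x_j\sin^2\varphi)\big).
\]
Let $g(a)=f(a)e^{\ii\varphi\ip ax}$, so that $|g|=f$. Expanding the product gives
\[
G(\xi):=\E_\mu[f\chi_\omega(\cdot,x+\xi)]=\sum_SG_S\prod_{j\in S}\xi_j,\qquad
G_S=\sum_{U\subseteq S}\hat g(U)(\ii\sin\varphi\cos\varphi)^{|U|}\prod_{j\in S\setminus U}(x_j\sin^2\varphi).
\]
By Cauchy--Schwarz,
\[
|G_S|^2\le2^{|S|}\sum_{U\subseteq S}\varphi^{2|U|}\varphi^{4|S\setminus U|}|\hat g(U)|^2 .
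\]
Under $Q_x$, the $\xi_j$ are independent, centered and bounded by $2r$. We can therefore couple $\xi$ with a uniform $\sigma\in\cube$ so that the $\sigma_j$ are independent given $\xi$ and $\E[2r\sigma\mid\xi]=\xi$. Multilinearity and Jensen's inequality give $\|G(\xi)\|_q\le\|G(2r\sigma)\|_q$. Put $\lambda=8qr^2\varphi^2\le1/(4b)$. Applying the two parts of~\eqref{eq:hyper} in turn,
\[
\|G(\xi)\|_q^2\le\sum_S(4qr^2)^{|S|}|G_S|^2\le(1+\lambda\varphi^2)^n\sum_U\lambda^{|U|}|\hat g(U)|^2\le e^{\lambda\omega^2}\|f\|_{1+\lambda}^2 .
\]
Since $\omega^2\le b$, we have $e^{\lambda\omega^2}\le e^{1/4}$. Since $f\le4^b$ is a density, $\E_\mu f^{1+\lambda}\le4^{b\lambda}$, and so $\|f\|_{1+\lambda}^2\le16^{b\lambda}\le2$. Thus $\|G(\xi)\|_q^2\le2e^{1/4}\le4$.
\end{proof}

\subsection{Supportive lemmas}

We work with the process of Lemma~\ref{lem:coins}. A quantity indexed by $s$ is \emph{predictable} if it is determined by $\varepsilon_1,\dots,\varepsilon_{s-1}$. For a set $\cS$ of steps, let $N(\cS)$ be the number of distinct players $i_s$ with $s\in\cS$.

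\begin{lemma}\label{lem:energy}
Let $u_{i,s}$ take values in a real Hilbert space, with deterministic initial values. Suppose that at step $s$ only $u_{i_s}$ changes, by $\varepsilon_s\Delta_s$, where $\Delta_s$ is predictable. Let $\cS\subseteq[T]$ be a set such that the event $s\in\cS$ is predictable, and the steps of each player in $\cS$ are consecutive among that player's steps. If $\|u_{i_s,s-1}\pm\Delta_s\|\le L$ for all $s\in\cS$ and both signs, then
\[
\E\Big[2^{-N(\cS)}\exp\Big(\frac1{2L^2}\sum_{s\in\cS}\|\Delta_s\|^2\Big)\Big]\le1 .
\]
\end{lemma}

\begin{proof}
For $s\in\cS$, convexity gives $\|u_{i_s,s-1}\|\le L$. Put
\[
Y_s=\frac{2L^2-\|u_{i_s,s}\|^2}{2L^2-\|u_{i_s,s-1}\|^2}\,\exp\Big(\frac{\|\Delta_s\|^2}{2L^2}\Big)>0,
\]
and put $Y_s=1$ for $s\notin\cS$. The conditional mean of $\|u_{i_s,s}\|^2$ given the past is $\|u_{i_s,s-1}\|^2+\|\Delta_s\|^2$. So the conditional mean of $Y_s$ is at most $(1-y)e^y\le1$, where $y=\|\Delta_s\|^2/(2L^2)$. Hence $\E\prod_sY_s\le1$. For each player who speaks in $\cS$, the fractions telescope to a number that is at least $1/2$.
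\end{proof}

\section{The bias inequality}\label{app:bias}

\subsection{One level of information}

Fix a $W$-test $h$ and numbers $0\le b'<b$ with $b\ge W^2$. The \emph{stage} $[b',b)$ and its contribution are
\[
\cS=\{s\le T:\ b'\le I_{i_s,s-1}<b\},\qquad \mathsf M(x)=\sum_{s\in\cS}\varepsilon_s\,\E_\mu[d_sh_x].
\]

\begin{lemma}\label{lem:stage}
Let $z\ge1$ and $m'\ge0$. Put $q_0=\lceil\log_2(32T^3)\rceil$ and $\kappa_0=32q_0bW^2$. For each of the following bounds, the probability that $N(\cS)\le m'$ and the bound fails is at most $3e^{-z}$:
\begin{align}
\max_x|\mathsf M(x)|&\le4\sqrt{(m'+n+z)(64bW^2+z)},\label{eq:stage1}\\
\max_x|\mathsf M(x)|&\le9\sqrt{(m'+\kappa_0+z)(\kappa_0+z)}.\label{eq:stage2}
\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:lift}, with $q=2$ for~\eqref{eq:stage1} and $q=q_0$ for~\eqref{eq:stage2}. Define
\[
u_{i,s}(\theta)=\E_\mu[f_{i,s}H(\cdot,\theta)],\qquad\Delta_s(\theta)=\E_\mu[d_sH(\cdot,\theta)],\qquad V(\theta)=\sum_{s\in\cS}\Delta_s(\theta)^2 .
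\]
For $s\in\cS$, both $f_{i_s,s-1}\pm d_s$ are densities bounded by $2^{b+1}\le4^b$. Thus, for every outcome of the signs and every $x$,
\begin{equation}\label{eq:bounded}
\|u_{i_s,s-1}\pm\Delta_s\|_{L^q(Q_x)}\le2,\qquad\|\Delta_s\|_{L^q(Q_x)}\le2\qquad(s\in\cS).
\end{equation}
Since $I_{i,s}$ is nondecreasing in $s$, the steps of each player in $\cS$ are consecutive among its steps.

\emph{Reduction to the quadratic variation.} For fixed $\theta$ and $\beta\in\R$, the inequality $\cosh y\le e^{y^2/2}$ gives
\[
\E\exp\Big(\beta\sum_{s\in\cS}\varepsilon_s\Delta_s(\theta)-\frac{\beta^2}2V(\theta)\Big)\le1 .
\]
By Markov's inequality, the $P$-average of this exponential is at most $e^z$ with probability at least $1-e^{-z}$. On that event,~\eqref{eq:dv} and parts 1) and 2) of Lemma~\ref{lem:lift} give
\[
\beta\,\mathsf M(x)\le\frac{\beta^2}2\,\E_{Q_x}V+\kappa+z\qquad\text{for all }x.
\]
Let $v>0$ be deterministic, and take $\beta=\pm\sqrt{2(\kappa+z)/v}$. Outside an event of probability $2e^{-z}$,
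\begin{equation}\label{eq:reduction}
\max_x\E_{Q_x}V\le v\quad\Longrightarrow\quad\max_x|\mathsf M(x)|\le\sqrt{2v(\kappa+z)} .
\end{equation}

\emph{Proof of~\eqref{eq:stage1}.} For fixed $x$, apply Lemma~\ref{lem:energy} in $L^2(Q_x)$ with $L=2$. It gives
$\E[2^{-N(\cS)}\exp(\E_{Q_x}V/8)]\le1$. Markov's inequality and a union bound over the $2^n$ colorings show that, with probability at least $1-e^{-z}$,
\[
\max_x\E_{Q_x}V\le8(N(\cS)+n+z).
\]
Now use~\eqref{eq:reduction} with $v=8(m'+n+z)$ and $\kappa=64bW^2$.

\emph{Proof of~\eqref{eq:stage2}.} For fixed $\theta$, let $\cS_\theta$ consist of the steps of $\cS$ strictly before the first $s\in\cS$ with $\max_\pm|u_{i_s,s-1}(\theta)\pm\Delta_s(\theta)|>4$. If there is no such step, let $\cS_\theta=\cS$. Put $V^*(\theta)=\sum_{s\in\cS_\theta}\Delta_s(\theta)^2$. Lemma~\ref{lem:energy} in $\R$, with $L=4$, gives
$\E[2^{-N(\cS)}\exp(V^*(\theta)/32)]\le1$. Average over $P$, and apply Markov's inequality and~\eqref{eq:dv}. With probability at least $1-e^{-z}$,
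\[
\max_x\E_{Q_x}V^*\le32(N(\cS)+\kappa_0+z).
\]
For every outcome of the signs and every $x$,~\eqref{eq:bounded} gives $Q_x(V\ne V^*)\le2T\,2^{-q_0}$. As $q_0\ge4$, it also gives $\|V\|_{L^2(Q_x)}\le4T$. By Cauchy--Schwarz,
\[
\E_{Q_x}(V-V^*)\le4T\sqrt{2T\,2^{-q_0}}\le1 .
\]
Now use~\eqref{eq:reduction} with $v=33(m'+\kappa_0+z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bias}}

\begin{proof}
By conditioning on its randomness, we may assume that the protocol is deterministic. Generate the leaf and the rows by Lemma~\ref{lem:coins}. Suppose that some stages partition $[0,b_*)$, where $b_*\ge2\ell$, and that the conclusion of Lemma~\ref{lem:coins}, part 3), holds. For every $x$,
\[
\sum_{i=1}^m\big(\E_\mu[f_{i,T}h_x]-\bar h\big)=\sum_{s\le T}\varepsilon_s\E_\mu[d_sh_x].
\]
The steps outside the stages belong to at most $4B/b_*$ players. For each such player they form a final segment of its steps, and their sum telescopes to at most $2$ in absolute value. The output $x$ is a function of the signs. Therefore
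\begin{equation}\label{eq:decomp}
\big|\E[\bias_h(A,x)\mid\text{signs}]\big|\le\sum_{\text{stages}}\max_{x'}|\mathsf M(x')|+\frac{8B}{b_*}.
\end{equation}
Given the signs, the $m$ terms $h_x(a_i)$ are independent and lie in $[-1,1]$.

1) Take $B=\delta^3n^2$, $D=n^4$, $\ell=\lfloor\delta^2n/2\rfloor$, $b_*=z=\delta^2n$ and the single stage $[0,b_*)$. For large $n$ we have $b_*\ge W^2$. Apply~\eqref{eq:stage1} with $m'=n$. The right side of~\eqref{eq:decomp} is then at most
\[
4\sqrt{3n\cdot65W^2\delta^2n}+8\delta n\le64W\delta n .
\]
By Hoeffding's inequality, the bias is within $\delta n$ of its conditional mean except with probability $2e^{-\delta^2n/2}$. For large $n$, the total failure probability is at most
\[
2^{-B}+n^42^{-\ell}+3e^{-\delta^2n}+2e^{-\delta^2n/2}\le e^{-\delta^2n/4}.
\]

2) Since $|\bias_h|\le2m$, we may assume $B\le m^2$. Take $D=B$, $\ell=\lceil2\log_2B\rceil$ and $z=q_0=O(\ln B)$. Put $b_k=2^{k+1}\ell B/m$, so that $b_0\ge\max\{2\ell,W^2\}$. Let $k_*$ be the least $k\ge0$ with $b_k\ge\sqrt B$. Then $k_*\le\log_2B$. Use the stages $[0,b_0)$ and $[b_{k-1},b_k)$ for $1\le k\le k_*$.

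At most $m_0=m$ players speak in the first stage. By Lemma~\ref{lem:coins}, at most $m_k=4B/b_{k-1}$ speak in stage $k\ge1$. For all $k\le k_*$,
\[
m_kb_k\le8\ell B,\qquad b_k\le2\ell\sqrt B .
\]
Apply~\eqref{eq:stage2} to each stage, noting that $z\le\kappa_0$. Stage $k$ contributes at most
\[
C\big(\sqrt{m_k\,q_0b_kW^2}+q_0b_kW^2\big)\le CW^2\sqrt B\,\ln^2B .
\]
The last term in~\eqref{eq:decomp} is at most $8\sqrt B$. So the right side of~\eqref{eq:decomp} is at most $CW^2\sqrt B\ln^3B$. The exceptional events have total probability at most
$2^{-B}+B2^{-\ell}+3(k_*+1)e^{-q_0}\le C/B$, and they contribute at most $2m\cdot C/B\le 2C$ to the expectation. Finally, the conditional variance of the bias is at most $m\le B$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:gauss}}

\begin{proof}
Let $\nu_x$ be the empirical law of the numbers $\ip{a_i}x/\sqrt n$. With probability at least $1-2e^{-n}$, the operator norm of $A$ is at most $C\sqrt n$~\cite[Theorem 4.4.5]{Ver}. Then $\nu_x$ belongs to the weakly compact set $\mathcal K$ of laws with second moment at most $C^2/\alpha$.

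The Gaussian distribution function is continuous. Hence the law of $Z$ has a weakly open neighborhood $\mathcal U$ on which the desired inequality holds. For each $\nu\in\mathcal K\setminus\mathcal U$, some function $h(s)=\cos\omega s$ or $\sin\omega s$ satisfies $\int h\,d\nu\ne\E h(Z)$. By compactness, there are a finite family $\mathcal H$ of such functions and a number $\eta>0$, depending only on $\alpha$ and $\zeta$, with
\[
\max_{h\in\mathcal H}\Big|\int h\,d\nu-\E h(Z)\Big|>\eta\qquad\text{for all }\nu\in\mathcal K\setminus\mathcal U .
\]
The functions in $\mathcal H$ are $W$-tests for a common $W$, and $\bar h\to\E h(Z)$ as $n\to\infty$. Apply part 1) of Theorem~\ref{thm:bias} to each of them, with $65W\delta\le\alpha\eta/2$. For $c=\min\{\delta^3,\delta^2/5\}$ and large $n$, we obtain $\nu_x\in\mathcal U$ with probability at least $1-e^{-cn}$.
\end{proof}

\section{Proof of main results}

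\subsection{Proof of Proposition~\ref{prop:spencer}}

\begin{proof}
If $\|Ax\|_\infty\le t\sqrt n$, then the empirical distribution function equals $1$ at $t$. Corollary~\ref{cor:gauss} with $\zeta=\Pr(Z>t)/2$ proves the first claim. A protocol of cost $cn^2\le n^4$ is a $(cn^2,n^4)$-protocol, so $\CC(n,t)=\Omega(n^2)$. For $t\ge6$, writing all the rows and using Theorem~\ref{thm:spencer} gives $\CC(n,t)\le2n^2$.

For set systems, take $n-1$ random rows $a_i$. Give player $i<n$ the set with indicator $(\mathbf 1+a_i)/2$, and give player $n$ the whole ground set. A coloring of discrepancy $t\sqrt n$ for these sets satisfies $|\ip{a_i}x|\le3t\sqrt n$ for all $i<n$. The first claim applies with $m=n-1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

\begin{proof}
Let $B$ be the cost. We first show that $B\ge n/2$. Otherwise at least $n/2$ players are silent at every leaf, and given the leaf their rows are independent and uniform. By the de Moivre--Laplace theorem, each of these rows violates the bound with probability at least $n^{-1+\gamma/3}$. The success probability is then at most $\exp(-n^{\gamma/3}/2)<1/2$.

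This proves the proposition when $t^2\ge\ln n$. So assume $t^2\le\ln n$, and also $B\le n^2$. Put $d=\lceil4t^4\ln n\rceil\le5\ln^3n$ and
\[
h(s)=\cos^{2d}\Big(\frac{s-t-1/t}{2t}\Big).
\]
The binomial expansion shows that $h$ is a $d$-test. For $|s|\le t$, the argument of the cosine has absolute value in $[1/(2t^2),3/2]$. Since $0\le\cos y\le e^{-y^2/2}$ on this range,
\[
0\le h(s)\le e^{-d/(4t^4)}\le1/n\qquad(|s|\le t).
\]
On the other hand, $\cos^{2d}y\ge1-dy^2$. Hence $h\ge3/4$ on the interval $|s-t-1/t|\le t/\sqrt d$, which lies inside $[t,t+2/t]$. There the Gaussian density is at least $e^{-t^2/2}/C$. Since $h\ge0$, the Berry--Esseen theorem gives
\[
\bar h\ge\frac{e^{-t^2/2}}{C\sqrt d}-\frac C{\sqrt n}.
\]
When the protocol succeeds, $\sum_ih_x(a_i)\le1$. Apply part 2) of Theorem~\ref{thm:bias} with the cost bound $B'=B+nd^2\le3d^2B$. It gives
\[
\tfrac12(n\bar h-1)\le\E|\bias_h(A,x)|\le Cd^2\sqrt{B'}\,\ln^3n .
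\]
Since $\sqrt n\le\sqrt{B'}$, we conclude that $n^2e^{-t^2}\le Cd^7B\ln^6n\le CB\ln^{27}n$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}

\begin{proof}
Since $ne^{-t^2/2}\ge1$, we have $k^2=O(n^2e^{-t^2})$. If $RK>n$, the output is correct by Theorem~\ref{thm:spencer}, and the cost is $2n^2\le2k^2\Lambda^{22}$. Assume from now on that $RK\le n$. The cost is
\[
Rn+O(k\cdot RK\log n)=O(n\Lambda^5+k^2\Lambda^{12}).
\]

Every block has size at most $w=2n/(RK)$. With probability $1-o(1)$ over $\tau$,
\begin{equation}\label{eq:blocks}
M_{iJ}^2\le8w\Lambda\quad\text{for all }i,J,\qquad\qquad\sum_JM_{iJ}^2\le(1+\eta)n\quad\text{for all }i .
\end{equation}
The first bound follows from Hoeffding's inequality, which gives failure probability $2n^{-4}$ for each pair. For the second, fix $i$. The variables $M_{iJ}^2$ are independent, with means at most $|J|$ and subexponential norms $O(w)$. Bernstein's inequality~\cite[Theorem 2.8.1]{Ver} gives failure probability at most $2\exp(-\eta^2RK/C)$, and $\eta^2RK\ge\Lambda^9$. Fix $\tau$ satisfying~\eqref{eq:blocks}.

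Let $Y_{i\rho}=\sum_{J}M_{iJ}z_J$, where $J$ runs over batch $\rho$. By Theorem~\ref{thm:gsw}, given the earlier rounds, $Y_{i\rho}$ is subgaussian with variance proxy $(1-\eta)^{-1}\sum_JM_{iJ}^2$, summed over the same batch. If $i\in F$ at the start of the round, it is also subgaussian with variance proxy $8w\Lambda k/\eta$. We draw three consequences.

\emph{Few players cross the threshold.} The proxies of a row sum to at most $n(1+\eta)/(1-\eta)$. By the maximal inequality for the exponential supermartingale, its running sum ever exceeds $(t-2\eta)\sqrt n$ in absolute value with probability at most
\[
2\exp\Big(-\frac{(t-2\eta)^2(1-\eta)}{2(1+\eta)}\Big)\le2\exp\Big(-\frac{t^2}2+\eta t^2+2\eta t\Big)\le41e^{-t^2/2}.
\]
Here we used $t^2\le2\Lambda$ and $\Lambda\ge8$. By Markov's inequality, with probability at least $9/10$ at most $k$ players cross. In that case each of them joins $F$ in the round in which it first crosses.

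\emph{Single rounds are small.} Each $Y_{i\rho}$ has proxy at most $2\cdot8w\Lambda K=32n/\Lambda^4$. So $|Y_{i\rho}|\le\eta\sqrt n$ for all $i$ and $\rho$, except with probability $2nRe^{-\Lambda^2/64}=o(1)$.

\emph{Rows in $F$ barely move.} The sum of $Y_{i\rho}$ over the rounds that start with $i\in F$ is subgaussian with proxy $R\cdot8w\Lambda k/\eta=16n/\Lambda^4$. So it is at most $\eta\sqrt n$ in absolute value for all $i$, except with probability $2ne^{-\Lambda^2/32}=o(1)$.

On these three events, every row satisfies $|\ip{a_i}x|\le(t-2\eta)\sqrt n+\eta\sqrt n+\eta\sqrt n=t\sqrt n$. The success probability is at least $9/10-o(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:query}}

\begin{proof}
To answer a query for $\|Ay\|_\infty$, run through $v=n,n-1,\dots,0$ and, for each $v$, through $i=1,\dots,n$. Player $i$ writes whether $|\ip{a_i}y|=v$, and the procedure stops at the first yes. This subprotocol has depth at most $n(n+1)$ and at most $n(n+1)$ reachable leaves. An entry query is answered by one player within the same bounds. Hence an algorithm with $c n^2/\log_2(n^2+n)$ queries, where $c\le1$, yields a $(cn^2,n^4)$-protocol. Proposition~\ref{prop:spencer} gives the lower bound.

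For the upper bound, a binary vector of length $n$ is determined by $O(n/\log n)$ subset sums~\cite{Lind}. The entry queries at $y$ and at $\mathbf 1$ give the sum of a row over $\{j:y_j=1\}$. So $O(n^2/\log n)$ queries determine $A$, and Theorem~\ref{thm:spencer} applies.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sampling}}

\begin{proof}
The constraint $y\in[-1,1]^n$ is public. For the other constraints, the players say in order whether theirs is violated, stopping at the first yes. This subprotocol has $n+1$ leaves and depth $n$. An algorithm with $cn^2/\ln n$ queries therefore yields a $(2cn^2,n^4)$-protocol. If its output $y$ lies in $[-1,1]^n$, let the protocol round $y$ to $x\in\cube$, with independent coordinates and $\E x=y$. Otherwise let $x$ be arbitrary.

Condition on $A$ and $y$, and suppose that $y\in K_A$ and $\|y\|_2^2\ge n/20$. Then $\ip{a_i}{x-y}$ is a sum of independent centered terms, each bounded by $2$, with total variance at most $0.95n$. For fixed $u$ and large $n$, Bernstein's inequality gives
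\[
\Pr\big(|\ip{a_i}x|>(u+1)\sqrt n\big)\le2e^{-u^2/1.91}.
\]
Choose $u$ so large that this is at most $p/4$, where $p=\Pr(|Z|>u+1)$. This is possible because $p=e^{-(1/2+o(1))u^2}$. With conditional probability at least $1/2$, at most a fraction $p/2$ of the rows then have $|\ip{a_i}x|>(u+1)\sqrt n$. This contradicts the conclusion of Corollary~\ref{cor:gauss} with $\zeta=p/5$. For small enough $c$, such a $y$ is therefore found with probability at most $2e^{-cn}$.

It remains to show that a uniform point of $K_A$ has $\|y\|_2^2\ge n/20$. By \v Sid\'ak's inequality~\cite{Sidak}, the standard Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. The body $K_A$ is the intersection of $2n$ such slabs of half-width $1$. Hence
\[
\operatorname{vol}(K_A)\ge(2\pi)^{n/2}\Pr(|Z|\le1)^{2n}\ge1 .
\]
The ball of radius $\sqrt{n/20}$ has volume at most $(2\pi e/20)^{n/2}=o(1)$. So, for every $A$, the set $\{y\in K_A:\|y\|_2^2\ge n/20\}$ has uniform measure $1-o(1)$, while the algorithm reaches it with probability $o(1)$ on average over $A$.
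\end{proof}

\end{document}
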